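\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{\textbf{On the breakdown of maximal foliations in general relativity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{{\noindent\it #1.}}{{\hfill$\Box$}\\}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\begin{document}
\maketitle

\begin{abstract}
By the bounded $L^2$ curvature theorem \cite{KRS15}, an asymptotically flat maximal foliation of a vacuum spacetime can be continued while the curvature stays bounded in $L^2$ and the leaves do not collapse. We remove the second condition and weaken the first to a scaling invariant one: the foliation can be continued as long as $\int\|\bar{R}m\|_{L^2(\Sigma_t)}^2\,dt$ is finite.

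The proof rests on a no local collapsing theorem for the Einstein equations, valid for large data and for every foliation with bounded mean curvature. An explicit singular solution shows that, for general foliations, $L^2$ bounds on the curvature do not give a continuation criterion.
\end{abstract}

\section{Introduction}

\subsection{Bounded $L^2$ curvature and the continuation problem}

Let $(\bar M,\bar g)$ be a smooth 4-dimensional vacuum spacetime. The induced metric $g$, second fundamental form $h$ and mean curvature $H$ of a spacelike hypersurface satisfy the constraint equations
\begin{equation}\label{con}
R+H^2-|h|^2=0,\qquad \mathrm{div}\,h-\nabla H=0 .
\end{equation}
Along a maximal foliation $\{\Sigma_t\}$ we have
\begin{equation}\label{max}
\bar g=-n^2dt^2+g_t,\qquad \partial_tg=2nh,\qquad H=0,\qquad \triangle n=|h|^2n .
\end{equation}
Asymptotically flat maximal foliations are understood as in \cite{CK93,KRS15}. In particular the leaves have one end and $n\to1$ at infinity, so $0<n\le1$ by the maximum principle. Apart from one application of \cite{KRS15}, we use only two facts about asymptotic flatness. First, each leaf is complete and has a chart at infinity in which
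\begin{equation}\label{AF}
g_{ij}=\delta_{ij}+O_2(r^{-\epsilon}),\qquad h_{ij}=O_1(r^{-1-\epsilon})
\end{equation}
for some $\epsilon>0$. Second, $n$ and $h$ are bounded on compact time intervals. We put
\begin{equation}
Q(t)=\int_{\Sigma_t}|\bar Rm|^2 ,
\end{equation}
where $|\bar Rm|^2$ is the sum of the squares of the components of the spacetime curvature in an orthonormal frame containing the unit normal. Up to a constant, $Q$ is the Bel--Robinson energy.

Chen and Wu \cite{CW26} recently used the mean curvature flow to construct a maximal foliation around an asymptotically flat Cauchy surface of small mean curvature. Once such a foliation exists, the basic question is how far it goes, and what must happen when it stops.

Anderson \cite{A01} showed, for constant mean curvature (CMC) foliations, that the curvature is unbounded at a breakdown. Klainerman and Rodnianski \cite{KR10} proved continuation under pointwise bounds on $h$ and $\nabla\log n$. Parlongue \cite{Pa10} and Wang \cite{W12} weakened these to bounds in $L^2_tL^\infty_x$ and $L^1_tL^\infty_x$ respectively. These conditions on $h$ and $\nabla \log n$ imply that $Q$ is bounded.

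It is expected that $Q$ alone is decisive. Klainerman, Rodnianski and Szeftel \cite{KRS15} stress that the bounded $L^2$ curvature conjecture should be read mainly as a continuation principle of this kind. Their theorem, however, bounds the time of existence in terms of $Q$ \emph{and} the volume radius of the leaf. Applied repeatedly, it leaves open that the volume radius tends to zero in finite time while $Q$ stays bounded.

The closest earlier work on this point is due to Reiris \cite{R10}, and the idea that the scalar curvature bound in (\ref{con}) should obstruct collapse is his. He records as a folklore conjecture that the CMC flow runs until the Bel--Robinson energy diverges. He proves continuation when the $L^4$ norm of the curvature, the diameter and $|H|+|H|^{-1}$ remain bounded.

\subsection{Strategy and main results}

For a Riemannian 3-manifold $(\Sigma,g)$ and $\Lambda\ge0$, let $C_S(g,\Lambda)$ be the best constant in
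\begin{equation}\label{Sob}
\|w\|_{L^6}^2\le C_S(g,\Lambda)\int_\Sigma|\nabla w|^2+\Lambda w^2,\qquad w\in C_0^\infty(\Sigma).
\end{equation}
On an asymptotically flat manifold $C_S(g,0)$ is finite and scaling invariant. Our main result is the following.

\begin{theorem}\label{main}
Let $\{\Sigma_t\}_{0\le t<T}$, $T\le\infty$, be an asymptotically flat maximal foliation of a vacuum spacetime. Suppose that
\begin{equation}\label{crit}
\mathcal K=\int_0^T\int_{\Sigma_t}|\bar Rm|^2\,d\mu_t\,dt<\infty .
\end{equation}
Then there is a constant $C_*$, depending only on $\mathcal K$ and $C_S(g_0,0)$, such that
\begin{equation}\label{apriori}
C_S(g_t,0)\le C_*,\qquad C_*^{-1}Q(0)\le Q(t)\le C_*Q(0),\qquad 0\le t<T .
\end{equation}
If $T<\infty$, the spacetime and the foliation extend smoothly beyond $T$. If $T=\infty$, the spacetime is flat.
\end{theorem}

\begin{remark}
Nothing is assumed to be small, and no bound is imposed for $t>0$ on the volume radius, the lapse or $h$. Under $\bar g\to\rho^2\bar g$ we have $t\to\rho t$ and $Q\to\rho^{-1}Q$, so $\mathcal K$ is scaling invariant. At a breakdown in finite time $T$, the theorem shows that $(T-t)^{\gamma}Q(t)$ is unbounded for every $\gamma<1$.
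\end{remark}

The new ingredient is a counterpart, for the Einstein equations, of Perelman's no local collapsing theorem \cite{Pe02}. Here $Ric$ is the Ricci curvature of the hypersurface.

\begin{theorem}\label{nlc}
Let $\Sigma$ be a connected 3-manifold. Let $X_t:\Sigma\to\bar M$, $0\le t<T$, be a smooth family of spacelike embeddings into a vacuum spacetime with $\partial_tX=nN$, where $N$ is the unit normal. Assume that the hypersurfaces are closed or asymptotically flat, and that $n$ and $h$ are bounded on compact time intervals. Assume that $H^2\le\Lambda$ for a constant $\Lambda\ge0$, with $\Lambda>0$ if $\Sigma$ is closed. Then
\begin{equation}\label{nlcest}
C_S(g_t,\Lambda)\le C\,C_S(g_0,\Lambda)\exp\Big(C\int_0^t\|n\|_{L^\infty}\big(\|Ric\|_{L^2}^2+\sqrt\Lambda\,\big)\,dt'\Big),
\end{equation}
where $C$ is a universal constant.
\end{theorem}

\begin{remark}
The Einstein equations enter only through $|h|^2\le R+H^2$. Hence Theorem \ref{nlc} holds for any matter with nonnegative energy density. The function $n$ may change sign, so the theorem also covers the mean curvature flow used in \cite{CW26}, where $n=H$.
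\end{remark}

\begin{corollary}\label{cmc}
Let $\{\Sigma_t\}_{t\in I}$ be a foliation of a vacuum spacetime by closed connected hypersurfaces of constant mean curvature $H=t$. Let $I$ be a bounded interval whose closure does not contain $0$. If $\int_IQ\,dt<\infty$, then the leaves have uniformly bounded diameter, and $vol(B(x,r))\ge vr^3$ for all $r\le1$, with $v>0$ independent of $x$ and $t$.
\end{corollary}

Some control of the foliation is necessary in these results.

\begin{theorem}\label{ex}
There is a smooth vacuum spacetime, foliated by compact spacelike hypersurfaces with boundary $\Sigma_t$, $-1\le t<0$, and contained in the future domain of dependence of $\Sigma_{-1}$, with the following properties. The lapse is bounded, and
\[
\sup_t\int_{\Sigma_t}|\bar Rm|^2+|Ric|^2+|\nabla h|^2+|h|^4<\infty .
\]
Nevertheless, the curvature blows up as $t\to0$, in a parallel frame along a timelike geodesic of finite length.
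\end{theorem}

We now describe the proof of Theorem \ref{nlc}. An $L^2$ bound on the curvature gives no pointwise control of $\partial_tg$, so the metrics $g_t$ cannot be compared with each other. Instead we differentiate a Sobolev constant in time. The derivative is governed by $\int|h||\nabla u|^2$, where $u$ is an extremal function. By (\ref{con}), it is enough to bound $\int (R+\Lambda)|\nabla u|$ and $\int|\nabla u|^3$.

We estimate these integrals by combining Bochner's formula with the Gauss--Bonnet theorem on the level sets of $u$. This technique comes from Stern \cite{S22}; see also \cite{MW23,AMO24} for Green's functions. When the Sobolev constant is large, most level sets have small Willmore energy, and there are two possibilities.

1) The level sets have no component of positive Euler characteristic. The scalar curvature bound then forces $u$ to behave like a harmonic function in dimension at most $7/3$. We show that this is incompatible with $u$ being extremal.

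2) Such components occur. Each of them then carries a definite amount of curvature, and the coarea formula bounds their total effect by $\|Ric\|_{L^2}^2$.

The resulting differential inequality for the Sobolev constant is linear, with a universal coefficient. This is why the scaling invariant condition (\ref{crit}) suffices.

The paper is organized as follows. In Section 2 we construct the extremal function. Section 3 contains the level set inequalities. In Section 4 we derive a fundamental gradient estimate, which is improved in Section 5. Theorem \ref{nlc} and Corollary \ref{cmc} are proved in Section 6, Theorem \ref{main} in Section 7, and Theorem \ref{ex} in Section 8.

Two questions remain open here. For closed CMC foliations we prove non-collapsing but not continuation, because the theorem of \cite{KRS15} concerns maximal foliations. Also, we do not know whether $d\mu_t\,dt$ in (\ref{crit}) can be replaced by the smaller spacetime measure $n\,d\mu_t\,dt$.

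\section{A variational form of the Sobolev constant}

In Sections 2--5 we fix a connected Riemannian 3-manifold $(\Sigma,g)$, closed or asymptotically flat, and a number $\Lambda>0$. We write $C_S=C_S(g,\Lambda)$, and $|\Omega|$ for the measure of a set $\Omega$. The letter $C$ denotes universal constants. Constants written $C_g$ may depend on all the data, and serve only to justify limits.

\subsection{Preliminaries}

Fix once and for all a smooth function $f\ge0$ on $\mathbb R$, supported in $[1,2]$, with $\int f=1$. Let $\Phi(s)=\int_0^sf$. Thus $0\le\Phi\le1$, $\Phi=0$ on $(-\infty,1]$, and $\Phi=1$ on $[2,\infty)$. For $w\in H^1(\Sigma)$ define
\begin{equation}
E(w)=\int_\Sigma|\nabla w|^2+\Lambda w^2,\qquad V(w)=\int_\Sigma\Phi(w),\qquad
\cS=\sup_{w\ne0}\frac{V(w)}{E(w)^3}.
\end{equation}
The advantage of $\cS$ over $C_S$ is that its extremal functions are bounded by $2$.

We shall use the following inequality, which goes back to Aubin \cite{Au76}. There are a universal constant $C_0$ and a compact set $\Omega_0\subset\Sigma$ such that
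\begin{equation}\label{Aubin}
\|w\|_{L^6}^2\le C_0\int_\Sigma|\nabla w|^2+C_g\int_{\Omega_0}w^2,\qquad w\in H^1(\Sigma).
\end{equation}
To see this, cover $\Sigma$ by finitely many charts in which $g$ is close to the Euclidean metric, using one exterior chart for the end. Take a subordinate partition $\sum\chi_i^2=1$, and add up the Euclidean Sobolev inequalities for the functions $\chi_iw$. The gradients $\nabla\chi_i$ have compact support, and (\ref{Aubin}) follows. In particular $C_S<\infty$.

The next lemma is standard; compare \cite{Ma11,He99}.

\begin{lemma}\label{equiv}
We have $\cS\le C_S^3\le C\cS$. Moreover $C_S\ge C^{-1}$, and
\begin{equation}\label{vol}
|B(x,r)|\ge C^{-1}C_S^{-3/2}r^3\qquad\text{if }\Lambda r^2\le1 .
\end{equation}
The estimate (\ref{vol}) also holds when $\Lambda=0$.
\end{lemma}

\begin{proof}
Since $\Phi(w)\le w^6$, we have $\cS\le C_S^3$. Conversely, let $w\ge0$, and for $j\in\mathbb Z$ put
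\[
w_j=2^{1-j}\min\{(w-2^j)_+,2^j\},\qquad
e_j=\int_{\{2^j<w<2^{j+1}\}}|\nabla w|^2+\Lambda4^j|\{w>2^j\}| .
\]
Then $E(w_j)\le4^{1-j}e_j$, $\sum e_j\le 2E(w)$, and $|\{w\ge2^{j+1}\}|\le V(w_j)\le\cS E(w_j)^3$. Hence
\[
\int w^6\le\sum_j2^{6j+12}|\{w\ge2^{j+1}\}|\le C\cS\sum_je_j^3\le C\cS E(w)^3 .
\]

Next let $\beta(r)=r^{-3}|B(x,r)|$. Inserting $(1-d(x,\cdot)/r)_+$ in (\ref{Sob}) gives $\beta(r/2)\le(16C_S\beta(r))^3$ when $\Lambda r^2\le1$. If $\beta(r)<\frac12(16C_S)^{-3/2}$, iteration yields $\beta(2^{-j}r)\to0$, which is impossible. This proves (\ref{vol}). Letting $r\to0$ in (\ref{vol}) gives $C_S\ge C^{-1}$.
\end{proof}

\subsection{The extremal function}

\begin{proposition}\label{exist}
If $\cS>64C_0^3$, then $\cS$ is attained by a smooth function $u$ with $0<u\le2$. It satisfies
\begin{equation}\label{EL}
\triangle u=G(u),\qquad G(s)=\Lambda s-\lambda f(s),\qquad \lambda=\frac{E(u)}{6V(u)} .
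\end{equation}
Moreover $|\nabla u|+|\nabla^2u|\le C_gu$, and $u\to0$ at infinity if $\Sigma$ is not closed.
\end{proposition}

\begin{proof}
We use the usual concentration-compactness argument. Let $u_j$ be a maximizing sequence. Replacing $u_j$ by $\min\{|u_j|,2\}$, we may assume $0\le u_j\le2$. Since $V(u_j)\le\int u_j^2\le\Lambda^{-1}E(u_j)$, the energies are bounded. Passing to a subsequence, let $E(u_j)\to E_*$.

Suppose that $E_*=0$, and let $w_j=(u_j-\frac12)_+$. Then
\[
\int w_j^2\le C\int u_j^6\le C_gE(u_j)^3=o(E(u_j)).
\]
By (\ref{Aubin}), $V(u_j)\le64\|w_j\|_{L^6}^6\le(64C_0^3+o(1))E(u_j)^3$. This contradicts the hypothesis, so $E_*>0$.

We may assume that $u_j\to u$ weakly in $H^1$, in $L^2_{loc}$ and almost everywhere. Now let $w_j=u_j-u$. Then $E(w_j)\to E'=E_*-E(u)$, and (\ref{Aubin}) gives $\limsup\|w_j\|_{L^6}^2\le C_0E'$. We have
\[
V(u_j)\le\int_{\{|w_j|\le1/2\}}\Phi(u_j)+64\|w_j\|_{L^6}^6 .
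\]
The first integrand is dominated by the indicator function of $\{u\ge\frac12\}$, so the first term tends to $V(u)$. Therefore
\[
\cS\,(E(u)+E')^3\le V(u)+64C_0^3E'^3\le\cS E(u)^3+64C_0^3E'^3 .
\]
It follows that $E'=0$ and that $u$ is a maximizer.

Equation (\ref{EL}) is the Euler--Lagrange equation. Elliptic regularity and the strong maximum principle show that $u$ is smooth and positive. If $\Sigma$ is not closed, interior estimates show that $\nabla u$ is bounded, so $u\in L^2$ implies $u\to0$. Outside a compact set we then have $\triangle u=\Lambda u$, and the Harnack and Schauder estimates give $|\nabla u|+|\nabla^2u|\le C_gu$ there. On the remaining compact set this bound follows from $u>0$.
\end{proof}

From now on $u$ is this function. We use the notation
\begin{equation}
E=E(u),\qquad V=V(u),\qquad \sigma=\Big(\frac{E^3}{V}\Big)^{1/2}=\cS^{-1/2},\qquad \cR=\int_\Sigma|Ric|^2 .
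\end{equation}
Let $\Gamma_s=\{u=s\}$. By Sard's theorem, almost every $s\in(0,2)$ is a regular value. For such $s$, the set $\Gamma_s$ is a closed surface, possibly empty or disconnected.

\begin{lemma}\label{basic}
For $0<s\le2$ we have
\begin{equation}\label{dist}
|\{u\ge s\}|\le64\,Vs^{-3},\qquad \Lambda\int_\Sigma u\le E .
\end{equation}
For regular values $s$ we have
\begin{equation}\label{flux}
\int_{\Gamma_s}|\nabla u|\le E,\qquad\text{and}\qquad
\int_{\Gamma_s}|\nabla u|\ge\frac E2-128\,\Lambda Vs^{-3}\quad\text{if }s\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=\lambda\int f(u)$. Testing (\ref{EL}) with $u$ gives $E=\lambda\int uf(u)$, so $m\le E\le2m$. Testing it with $u_s=\min\{u,s\}$ gives
\[
E(u_s)\le\int|\nabla u_s|^2+\Lambda uu_s=\lambda\int f(u)u_s\le sE .
\]
Dividing by $s$ and letting $s\to0$, we get $\Lambda\int u\le E$. Since $2u_s/s=2$ on $\{u\ge s\}$, we also get
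\[
|\{u\ge s\}|\le V(2u_s/s)\le\cS\,(4E/s)^3=64Vs^{-3}.
\]
Finally, the divergence theorem gives $\int_{\Gamma_s}|\nabla u|=\int_{\{u>s\}}(\lambda f(u)-\Lambda u)$. This is at most $m$. For $s\le1$ it is at least $m-2\Lambda|\{u>s\}|$.
\end{proof}

\section{Level set inequalities}

Where $\nabla u\ne0$, let $\nu=-\nabla u/|\nabla u|$. Let $A$, $\theta=\mathrm{div}\,\nu$ and $K$ be the second fundamental form, the mean curvature and the Gauss curvature of the level sets. For regular values $s$ define
\begin{equation}
\begin{aligned}
&a(s)=\mathrm{area}(\Gamma_s), && F(s)=\int_{\Gamma_s}|\nabla u|^2, && P(s)=\int_{\Gamma_s}\theta|\nabla u|,\\
&W(s)=\int_{\Gamma_s}\theta^2, && \omega(s)=\int_{\Gamma_s}|Ric|, && J(s)=\int_{\Gamma_s}|A|^2+Ric(\nu,\nu).
\end{aligned}
\end{equation}
Integrals in $s$ are taken over $(0,2)$ unless otherwise indicated. By the Cauchy--Schwarz inequality, (\ref{flux}) and the coarea formula,
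\begin{equation}\label{CS}
P^2\le WF,\qquad
\int\omega^2ds\le\int\Big(\int_{\Gamma_s}|\nabla u|\Big)\Big(\int_{\Gamma_s}\frac{|Ric|^2}{|\nabla u|}\Big)ds\le E\cR .
\end{equation}
The second estimate is where the exponent $2$ for the curvature is used.

\begin{lemma}\label{Bochner}
For every smooth $\varphi\ge0$ on $[0,2]$,
\begin{equation}\label{B}
\int\varphi J\,ds\le\int\varphi''F+(\varphi'G-\varphi G')a\,ds .
\end{equation}
For every smooth $\psi$ on $(0,2]$ such that $s|\psi|+s^2|\psi'|$ is bounded,
\begin{equation}\label{C}
\int\psi P\,ds=-\int\psi'F\,ds-2\int\psi Ga\,ds .
\end{equation}
Moreover $\int s^{-2}F\,ds<\infty$.
\end{lemma}

\begin{proof}
Assume first that $\varphi$ and $\psi$ vanish near $0$, so that $\varphi(u)$ and $\psi(u)$ have compact support. Let $v_\varepsilon=(|\nabla u|^2+\varepsilon)^{1/2}$. By Bochner's formula and (\ref{EL}),
\[
\triangle v_\varepsilon=\frac{|\nabla^2u|^2+Ric(\nabla u,\nabla u)+G'(u)|\nabla u|^2}{v_\varepsilon}-\frac{|\nabla^2u(\nabla u,\cdot)|^2}{v_\varepsilon^3}.
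\]
Where $\nabla u\neq0$ we have $|\nabla^2u|^2-|\nabla^2u(\nu,\cdot)|^2\ge|A|^2|\nabla u|^2$. Therefore
\[
\triangle v_\varepsilon\ge\frac{|\nabla u|^2}{v_\varepsilon}\big(|A|^2+Ric(\nu,\nu)+G'(u)\big),
\]
where the right hand side is understood to be zero at critical points. Multiply by $\varphi(u)$, integrate, and use
\[
\int\varphi(u)\triangle v_\varepsilon=\int v_\varepsilon\big(\varphi''(u)|\nabla u|^2+\varphi'(u)G(u)\big).
\]
Now let $\varepsilon\to0$, using monotone convergence for the term with $|A|^2$ and dominated convergence for the others. The coarea formula gives (\ref{B}).

Next, the vector field $|\nabla u|\nabla u$ is $C^1$. Since $\triangle u=\nabla^2u(\nu,\nu)-\theta|\nabla u|$, its divergence is
\[
\mathrm{div}(|\nabla u|\nabla u)=\theta|\nabla u|^2+2G(u)|\nabla u| ,
\]
and it vanishes at critical points. Multiplying by $\psi(u)$ and integrating gives (\ref{C}).

For general $\varphi$ and $\psi$, multiply them by $\zeta(s/\varepsilon)$, where $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. We have $|\nabla u|+|\theta||\nabla u|\le C_gu$ and $|G(u)|\le C_gu$. Hence the terms containing derivatives of $\zeta$ are bounded by $C_g\int_{\{u<2\varepsilon\}}u$, which tends to zero because $u\in L^1$. The other terms converge for the same reason, except the one with $|A|^2$, to which Fatou's lemma applies. Finally, $\int s^{-2}F\,ds=\int u^{-2}|\nabla u|^3\le C_g\int u<\infty$.
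\end{proof}

We call a regular value \emph{exceptional} if it belongs to the set
\begin{equation}\label{Z}
\cZ=\{s:\ W(s)+20\,\omega(s)^2\ge20\}.
\end{equation}

\begin{lemma}\label{GB}
For every regular value $s$,
\begin{equation}\label{GB1}
J(s)\ge\frac12\int_{\Gamma_s}R+\frac9{20}W(s)-\omega(s)^2 .
\end{equation}
If $s\notin\cZ$, then
\begin{equation}\label{GB2}
J(s)\ge\frac12\int_{\Gamma_s}R+\frac34W(s).
\end{equation}
\end{lemma}

\begin{proof}
The Gauss equation reads $K=\frac R2-Ric(\nu,\nu)+\frac12(\theta^2-|A|^2)$. Since $|A|^2\ge\frac12\theta^2$ and $|\frac R2-Ric(\nu,\nu)|\le|Ric|$, it implies
\begin{equation}\label{Gauss}
|A|^2+Ric(\nu,\nu)\ge\frac R2+\frac34\theta^2-K,\qquad K\le|Ric|+\frac14\theta^2 .
\end{equation}
Let $\Gamma$ be a component of $\Gamma_s$ with positive Euler characteristic. Put $\omega_\Gamma=\int_\Gamma|Ric|$ and $W_\Gamma=\int_\Gamma\theta^2$. By the Gauss--Bonnet theorem,
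\[
2\pi\le\int_\Gamma K\le\omega_\Gamma+\frac14W_\Gamma .
\]
Thus either $\omega_\Gamma\ge1$ or $W_\Gamma>20$. In both cases $s\in\cZ$ and $\omega_\Gamma\le\omega_\Gamma^2+\frac1{20}W_\Gamma$, so that
\[
\int_\Gamma K\le\omega_\Gamma^2+\frac3{10}W_\Gamma .
\]
On every other component $\int K\le0$. We now sum the first inequality of (\ref{Gauss}) over the components. Since $\sum\omega_\Gamma^2\le\omega(s)^2$, this gives (\ref{GB1}). If $s\notin\cZ$, no component has positive Euler characteristic, and we get (\ref{GB2}).
\end{proof}

\section{A fundamental gradient estimate}

In this section and the next we assume that
\begin{equation}\label{scal}
R+\Lambda\ge0 .
\end{equation}

\begin{proposition}\label{first}
Under (\ref{scal}), we have
\begin{equation}\label{est1}
\int_\Sigma(R+\Lambda)|\nabla u|+\int\big(\Lambda a+W+s^{-2}F\big)ds+\operatorname*{ess\,sup}_sF\le C(\sigma+E\cR).
\end{equation}
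\end{proposition}

\begin{proof}
Take $\varphi=1$ in (\ref{B}). This gives
\[
\int J\,ds\le-\Lambda\int a\,ds+\lambda\int f'a\,ds .
\]
By (\ref{dist}) and the value of $\lambda$,
\[
\lambda\int|f'|a\,ds\le C\frac EV\int_{\{u\ge1\}}|\nabla u|\le C\frac EV\,V^{1/2}E^{1/2}=C\sigma .
\]
Combining this with (\ref{GB1}) and (\ref{CS}), and using $\int a\,ds=\int_\Sigma|\nabla u|$, we obtain
\begin{equation}\label{est2}
\frac12\int_\Sigma(R+\Lambda)|\nabla u|+\frac\Lambda2\int a\,ds+\frac9{20}\int W\,ds\le C\sigma+E\cR .
\end{equation}
All three terms on the left are nonnegative.

Next take $\psi=1/s$ in (\ref{C}). Since $G(s)\le\Lambda s$ and $P^2\le WF$,
\[
\int\frac F{s^2}\,ds\le\int\frac Ps\,ds+2\Lambda\int a\,ds\le\frac12\int\frac F{s^2}\,ds+\frac12\int W\,ds+2\Lambda\int a\,ds .
\]
The left hand side is finite, so it is bounded by $C(\sigma+E\cR)$.

Finally, let $\psi$ approximate the indicator function of $(0,s)$ in (\ref{C}). For almost every $s$ we find
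\[
F(s)=\int_0^s(P+2Ga)\,ds'\le\int\Big(\frac{W+F}2+4\Lambda a\Big)ds'\le C(\sigma+E\cR).
\]
\end{proof}

\section{Improved gradient estimate}

The term $\sigma$ in (\ref{est1}) is already present in Euclidean space. We show that it can be absorbed into the other terms when the Sobolev constant is large. The proof uses the better coefficient $\frac34$ in (\ref{GB2}).

\begin{proposition}\label{second}
There is a universal constant $\delta\in(0,1)$ such that, if (\ref{scal}) holds and $\sigma\le\delta$, then
\begin{equation}
\delta\sigma\le E\,(\cR+\sqrt\Lambda\,).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that
\begin{equation}\label{hyp}
\sigma\le\delta,\qquad E\,(\cR+\sqrt\Lambda\,)\le\delta\sigma .
\end{equation}
We derive a contradiction when $\delta$ is small.

\emph{Step 1: the error terms are small.}
By (\ref{est1}), (\ref{CS}) and (\ref{hyp}),
\begin{equation}\label{s1}
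\int\big(W+s^{-2}F\big)ds+\operatorname*{ess\,sup}_sF\le C\sigma,\qquad\int\omega^2ds\le\delta\sigma .
\end{equation}
Chebyshev's inequality and (\ref{Z}) then give $|\cZ|\le C\sigma\le C\delta$. Consequently
\begin{equation}\label{s2}
\int_{\cZ}|P|\,ds\le\Big(\int W\,ds\Big)^{1/2}\Big(|\cZ|\operatorname*{ess\,sup}_sF\Big)^{1/2}\le C\delta^{1/2}\sigma .
\end{equation}
By H\"older's inequality and (\ref{dist}),
\begin{equation}\label{s3}
\Lambda\int a\,ds\le\Lambda\Big(\int_\Sigma\frac{|\nabla u|^3}{u^2}\Big)^{1/3}\Big(\int_\Sigma u\Big)^{2/3}\le C\sigma^{1/3}(E\sqrt\Lambda\,)^{2/3}\le C\delta^{2/3}\sigma .
\end{equation}
Since $\sigma^2=E^3/V$, (\ref{hyp}) also gives
\begin{equation}\label{s4}
\Lambda V\le\delta^2E .
\end{equation}

\emph{Step 2: decay of $F$ at small levels.}
Let $s_0\in(0,\frac12)$ be a constant to be chosen. Fix a smooth function $\eta\ge0$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,2]$. Put
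\[
\varphi(s)=\frac{\eta(s)}{(s+s_0)^2},\qquad\alpha(s)=\frac3{s+s_0}.
\]
On the support of $\varphi$ we have $G(s)=\Lambda s$.

From $\int_{\Gamma_s}(\theta-\alpha|\nabla u|)^2\ge0$ we get $W\ge2\alpha P-\alpha^2F$. We use (\ref{GB2}) outside $\cZ$ and (\ref{GB1}) on $\cZ$. Together with (\ref{scal}), they give, for almost every $s$,
\[
J\ge\frac32\alpha P-\frac34\alpha^2F-\frac\Lambda2a-\omega^2-\frac32\alpha|P|\mathbf 1_{\cZ}.
\]
Insert this in (\ref{B}), and rewrite $\int\alpha\varphi P\,ds$ by means of (\ref{C}). All the terms involving $\Lambda a$, $\omega^2$ or $\cZ$ are controlled by (\ref{s1})--(\ref{s3}). We obtain
\begin{equation}\label{s5}
\int\Big(-\varphi''-\frac32(\alpha\varphi)'-\frac34\alpha^2\varphi\Big)F\,ds\le C(s_0)\,\delta^{1/2}\sigma ,
\end{equation}
where $C(s_0)$ depends only on $s_0$. On $[0,\frac12]$ the expression in parentheses equals
\[
\Big(-6+\frac{27}2-\frac{27}4\Big)(s+s_0)^{-4}=\frac34(s+s_0)^{-4}.
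\]
On $[\frac12,2]$ it is bounded by a universal constant, and $\int F\,ds\le C\sigma$. Hence, if $\delta$ is so small that $C(s_0)\delta^{1/2}\le1$, then
\begin{equation}\label{s6}
\int_{\{u<s_0\}}|\nabla u|^3=\int_0^{s_0}F\,ds\le Cs_0^4\,\sigma ,
\end{equation}
with $C$ independent of $s_0$.

\emph{Step 3: the contradiction.}
Let $\Omega=\{s_0/2<u<s_0\}$. By (\ref{flux}) and (\ref{s4}), if $\delta$ is small in terms of $s_0$, then $\int_{\Gamma_s}|\nabla u|\ge E/4$ for almost every $s\in(s_0/2,s_0)$. By the coarea formula, H\"older's inequality, (\ref{s6}) and (\ref{dist}),
\[
\frac{s_0E}8\le\int_\Omega|\nabla u|^2\le\Big(\int_\Omega|\nabla u|^3\Big)^{2/3}|\Omega|^{1/3}
\le C(s_0^4\sigma)^{2/3}(Vs_0^{-3})^{1/3}=Cs_0^{5/3}E .
\]
This is false for a small universal $s_0$. We fix such an $s_0$ first, and then choose $\delta$.
\end{proof}

Since $u\le2$, we have $\int_\Sigma|\nabla u|^3\le4\int s^{-2}F\,ds$. Propositions \ref{exist}, \ref{first} and \ref{second} therefore give the following.

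\begin{theorem}\label{key}
Let $\cS_1=\max\{64C_0^3,\delta^{-2}\}$. If $R+\Lambda\ge0$ and $\cS>\cS_1$, then $\cS$ is attained by a function $u$ satisfying
\begin{equation}\label{keyest}
\int_\Sigma(R+\Lambda)|\nabla u|+\int_\Sigma|\nabla u|^3\le C\big(\|Ric\|_{L^2}^2+\sqrt\Lambda\,\big)E(u).
\end{equation}
\end{theorem}

\section{No local collapsing}

\begin{proof}[Proof of Theorem \ref{nlc}]
Assume first that $\Lambda>0$. On $\Sigma$ we have
\[
\partial_tg=2nh,\qquad\partial_td\mu=nH\,d\mu .
\]
By (\ref{con}), $|h|^2=R+H^2\le R+\Lambda$. In particular (\ref{scal}) holds at every time.

Write $E_t$, $V_t$ and $\cS(t)$ for the quantities of Section 2 computed with $g_t$. Since $nh$ is bounded on compact time intervals, $\log\cS(t)$ is locally Lipschitz. Let $t>0$ be a time at which it is differentiable and $\cS(t)>\cS_1$. Let $u$ be the extremal function given by Theorem \ref{key} at this time. Keeping $u$ fixed, the function
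\[
t'\mapsto\log\cS(t')-\log V_{t'}(u)+3\log E_{t'}(u)
\]
is nonnegative and vanishes at $t'=t$. Hence its derivative vanishes there.

We have $|\partial_tV_t(u)|\le\|n\|_{L^\infty}\sqrt\Lambda\,V_t(u)$ and
\[
|\partial_tE_t(u)|\le\|n\|_{L^\infty}\Big(\sqrt\Lambda\,E_t(u)+2\int_\Sigma|h||\nabla u|^2\Big).
\]
By the constraint equation and (\ref{keyest}),
\[
\int_\Sigma|h||\nabla u|^2\le\Big(\int_\Sigma(R+\Lambda)|\nabla u|\Big)^{1/2}\Big(\int_\Sigma|\nabla u|^3\Big)^{1/2}
\le C\big(\|Ric\|_{L^2}^2+\sqrt\Lambda\,\big)E_t(u).
\]
It follows that, for almost every $t$,
\begin{equation}\label{ode}
\Big|\frac d{dt}\log\max\{\cS(t),\cS_1\}\Big|\le C\|n\|_{L^\infty}\big(\|Ric\|_{L^2}^2+\sqrt\Lambda\,\big).
\end{equation}
By Lemma \ref{equiv}, $\max\{\cS(t),\cS_1\}$ is comparable to $C_S(g_t,\Lambda)^3$ with universal constants. Integrating (\ref{ode}) gives (\ref{nlcest}).

If $\Lambda=0$, apply the result with $\Lambda'>0$ in place of $\Lambda$, and let $\Lambda'\to0$. Since $C_S(g,\Lambda')$ increases to $C_S(g,0)$, we obtain (\ref{nlcest}) again.
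\end{proof}

To pass from $Ric$ to $\bar Rm$ we need a known estimate (see \cite{CK93,KR10}). We include the proof to show that no Sobolev constant enters.

\begin{lemma}\label{Ricci}
Let $\Sigma$ be a spacelike hypersurface in a vacuum spacetime, either closed with constant mean curvature, or asymptotically flat and maximal. Then
\begin{equation}
\int_\Sigma|Ric|^2+|\nabla h|^2+|h|^4\le C\int_\Sigma|\bar Rm|^2+H^4 .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $b=h-\frac H3g$ is trace free and divergence free. The Codazzi and Gauss equations give
\begin{equation}\label{GC}
\nabla_ib_{jk}-\nabla_jb_{ik}=\bar R_{ijk0},\qquad
R_{ij}=\bar R_{i0j0}+b^2_{ij}-\frac H3b_{ij}-\frac29H^2g_{ij}.
\end{equation}
Integrate by parts and commute derivatives; by (\ref{AF}) there is no contribution from infinity. In dimension three the result is
\[
\frac12\int_\Sigma|\bar R_{ijk0}|^2=\int_\Sigma|\nabla b|^2+3R_{ij}b^2_{ij}-\frac12R|b|^2 .
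\]
Since $R=|b|^2-\frac23H^2$ and $\mathrm{tr}\,b^4=\frac12|b|^4$, we have
\[
3R_{ij}b^2_{ij}-\frac12R|b|^2\ge|b|^4-C\big(|\bar Rm||b|^2+|H||b|^3+H^2|b|^2\big)\ge\frac12|b|^4-C\big(|\bar Rm|^2+H^4\big).
\]
This bounds $\int|\nabla b|^2+|b|^4$. The bound for $Ric$ then follows from (\ref{GC}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmc}]
The normal speed satisfies $\triangle n-|h|^2n=\partial_tH=1$. Since $|h|^2\ge H^2/3$, the maximum principle gives $|n|\le3/H^2$. Thus $n$ is bounded on $I$, and so is the volume of the leaves. By Lemma \ref{Ricci}, $\int_I\|Ric\|_{L^2}^2dt<\infty$.

Apply Theorem \ref{nlc} with $\Lambda=\sup_IH^2$, forward and backward from a fixed leaf. It shows that $C_S(g_t,\Lambda)$ is bounded on $I$. The lower bound for the volumes of balls follows from (\ref{vol}). Together with the bound on the total volume, it bounds the number of disjoint unit balls, and hence the diameter.
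\end{proof}

\section{Continuation of maximal foliations}

We use the bounded $L^2$ curvature theorem in the following form.

\begin{theorem}[Klainerman--Rodnianski--Szeftel \cite{KRS15}]\label{KRS}
For every $v>0$ there are constants $\tau_0=\tau_0(v)>0$ and $C_1=C_1(v)>1$ with the following property. Let $\Sigma_{t_0}$ be a leaf of an asymptotically flat maximal foliation of a vacuum spacetime. Suppose that $Q(t_0)\le1$, and that $|B(x,r)|\ge vr^3$ for all $x\in\Sigma_{t_0}$ and $r\le1$. Then the spacetime and the foliation can be continued smoothly to the interval $|t-t_0|\le\tau_0$, and $Q(t)\le C_1$ on this interval.
\end{theorem}

In \cite{KRS15} the hypothesis is stated in terms of $\|Ric\|_{L^2}$ and $\|\nabla h\|_{L^2}$, which are controlled by Lemma \ref{Ricci}. The statement for $t<t_0$ follows by time reversal. See also Czimek \cite{Cz19} for the reduction to small data.

\medskip

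\begin{proof}[Proof of Theorem \ref{main}]
We have $0<n\le1$ and $H=0$. Theorem \ref{nlc} with $\Lambda=0$ and Lemma \ref{Ricci} give
\begin{equation}
C_S(g_t,0)\le C\,C_S(g_0,0)\,e^{C\mathcal K},\qquad0\le t<T .
\end{equation}
By (\ref{vol}), there is $v>0$, depending only on $\mathcal K$ and $C_S(g_0,0)$, such that $|B(x,r)|\ge vr^3$ on every leaf and for \emph{all} $r>0$. This bound is scaling invariant. Let $\tau_0$ and $C_1$ be the corresponding constants of Theorem \ref{KRS}.

Let $t'\in[0,T)$ and let $\rho>0$ satisfy $\rho\ge Q(t')$. We apply Theorem \ref{KRS} to the metric $\rho^2\bar g$. It shows that the foliation can be continued to the interval $|t-t'|\le\tau_0/\rho$, and that
\begin{equation}\label{step}
Q(t)\le C_1\rho\qquad\text{for }|t-t'|\le\tau_0/\rho .
\end{equation}
If $Q(t')=0$ for some $t'$, we let $\rho\to0$. Then the foliation exists for all time and $Q\equiv0$, and the theorem is proved. So we may assume that $Q>0$.

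\textbf{Claim}: if $t,t'\in[0,T)$ and $|t-t'|\le\tau_0/(C_1Q(t'))$, then
\begin{equation}\label{two}
C_1^{-1}Q(t')\le Q(t)\le C_1Q(t').
\end{equation}
The upper bound is (\ref{step}) with $\rho=Q(t')$. It implies $|t-t'|\le\tau_0/Q(t)$. We may therefore apply (\ref{step}) with $t$ and $t'$ interchanged, and this gives the lower bound.

Now put $t_0=0$ and, as long as $t_j<T$, define
\[
t_{j+1}=t_j+\frac{\tau_0}{C_1Q(t_j)} .
\]
Whenever $t_{j+1}<T$, the Claim gives
\[
\int_{t_j}^{t_{j+1}}Q\,dt\ge\frac{\tau_0}{C_1^2}.
\]
Hence there is an index $l\le C_1^2\mathcal K/\tau_0$ with $t_l<T\le t_{l+1}$. In particular $T$ is finite, so the case $T=\infty$ occurs only when $Q\equiv0$. Iterating (\ref{two}), we get
\[
C_1^{-l-1}Q(0)\le Q(t)\le C_1^{l+1}Q(0),\qquad0\le t<T,
\]
which completes the proof of (\ref{apriori}). Finally, the foliation can be continued from $\Sigma_{t_l}$ up to the time
\[
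t_l+\frac{\tau_0}{Q(t_l)}>t_{l+1}\ge T .
\]
\end{proof}

\section{A singularity with bounded $L^2$ curvature}

The metric used below is known. It is a self-similar Einstein--Rosen wave \cite{HNN09}, and it is the lift of one of Garfinkle's $2+1$ dimensional solutions \cite{G01}. What we add is the choice of the parameter and of the foliation, and the $L^2$ bound.

\medskip

\begin{proof}[Proof of Theorem \ref{ex}]
Let $z$ and $\vartheta$ be $2\pi$-periodic. For $x>y$, the Einstein--Rosen metric
\begin{equation}
\bar g=e^{2\phi}dz^2+e^{-2\phi}\Big(-e^{2\kappa}dx\,dy+\frac{(x-y)^2}4d\vartheta^2\Big)
\end{equation}
is vacuum if
\[
2(x-y)\phi_{xy}=\phi_x-\phi_y,\qquad\kappa_x=(x-y)\phi_x^2,\qquad\kappa_y=-(x-y)\phi_y^2 .
\]
For $x,y>0$ and any constant $k$, these equations are solved by
\[
\phi=2k\log(\sqrt x+\sqrt y),\qquad e^{2\kappa}=\Big(\frac{(\sqrt x+\sqrt y)^2}{4\sqrt{xy}}\Big)^{4k^2}.
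\]
Both functions are symmetric in $x,y$, and $\kappa=0$ when $x=y$. Hence the metric is smooth on the axis $x=y>0$.

Take $k=3/\sqrt{20}$, $x=p^{10}$ and $y=q^{10}$. With $w=p^5+q^5$ and $c=100\cdot4^{-9/5}$, the metric becomes
\begin{equation}\label{metric}
\bar g=w^{4k}dz^2+w^{-4k}\Big(-c\,w^{18/5}dp\,dq+\frac{(p^{10}-q^{10})^2}4d\vartheta^2\Big).
\end{equation}
It is analytic in the larger region $p>|q|$, and is therefore vacuum there. We orient time so that $p$ and $q$ decrease to the future.

On the cone $\mathcal C=\{p>0,\ -(2-\sqrt3)p\le q\le p\}$ define
\[
t=-(p^2+4pq+q^2)\le0 .
\]
This function is smooth on the axis, by symmetry. Both $\partial_pt$ and $\partial_qt$ are comparable to $-p$ on $\mathcal C$, so $dt$ is timelike. Our spacetime is
\[
\mathcal D=\mathcal C\cap\{-1\le t<0,\ q\ge-1\}.
\]
On $\mathcal D$ we have $p\le5$, and the leaves $\Sigma_t$ are solid tori. Along past directed causal curves $q$ does not decrease. Hence $\mathcal D$ lies in the future domain of dependence of $\Sigma_{-1}$.

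Let $\gamma=10(1-k)\approx3.29$. The map $(p,q)\to(\mu p,\mu q)$, combined with a rescaling of $z$, is a local homothety. It multiplies lengths by $\mu^{\gamma}$ and sends leaves to leaves. Since $\mathcal C$ is compact modulo these dilations,
\[
|\bar Rm|+|Ric|+|\nabla h|+|h|^2\le Cp^{-2\gamma},\qquad n\le Cp^{\gamma-2}.
\]
In particular the lapse is bounded. Along the leaves $|dq/dp|$ is comparable to $1$, so (\ref{metric}) gives
\[
d\mu_t\le Cp^{2\gamma+10k-1}\,dp\,d\vartheta\,dz .
\]
Since $k>2/3$, we have $10k-2\gamma=30k-20>0$. Therefore, uniformly in $t$,
\[
\int_{\Sigma_t}|\bar Rm|^2+|Ric|^2+|\nabla h|^2+|h|^4\le C\int_0^5p^{10k-2\gamma-1}dp<\infty .
\]

The axis is the fixed set of the rotations, so it is totally geodesic. Its induced metric is $-d\ell^2+c'\ell^{2\beta}dz^2$, where $c'>0$, $\ell$ is a positive multiple of $p^\gamma$, and $\beta=k/(1-k)>2$. The curves $z=\mathrm{const}$ on the axis are timelike geodesics, and they reach $\ell=0$ in finite proper time as $t\to0$. The tangent plane of the axis is parallel along them. Its sectional curvature has absolute value $\beta(\beta-1)\ell^{-2}$, which tends to infinity.
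\end{proof}

\end{document}
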